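\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\pz}{\pi_0^{\mathbb{A}^1}}
\newcommand{\piet}{\pi_1^{\mathrm{et}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rk}{rk}

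\title[$\A^1$-homotopy types of smooth affine surfaces]{$\A^1$-homotopy types and characterisation of smooth affine surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify smooth affine surfaces over an algebraically closed field of characteristic zero up to $\A^1$-weak equivalence. Such a surface is characterised by its $\A^1$-homotopy type exactly when it has non-negative logarithmic Kodaira dimension or is a cylinder over an open subset of the affine line. It is $\A^1$-connected exactly when it is $\A^1$-weakly equivalent to a wedge of projective lines.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much of an affine variety can be recovered from its invariants? For the affine plane there are several answers. Ramanujam \cite{ra} recognised it among smooth complex surfaces by contractibility and simple connectivity at infinity. The work of Fujita, Miyanishi and Sugie recognises it by its Picard group, its units and its logarithmic Kodaira dimension $\bar\kappa$ (see \cite{ms}, \cite{mi}). Choudhury and Roy showed that one invariant is enough: in characteristic zero, a smooth affine surface with the $\A^1$-homotopy type of a point is isomorphic to $\A^2$ \cite[Theorem 1.1]{cr}. In this article we extend their theorem from the homotopy type of a point to all homotopy types of smooth affine surfaces.

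Let $k$ be a field. A variety is a separated, geometrically integral $k$-scheme of finite type. A sheaf is a Nisnevich sheaf of sets on the category $Sm/k$ of smooth $k$-schemes of finite type. We write $X\simeq Y$ if $X$ and $Y$ are isomorphic in the unstable $\A^1$-homotopy category $\mathbf{H}(k)$ of Morel and Voevodsky \cite{mv}, and we keep $\cong$ for isomorphisms of varieties, sheaves or groups. The properties of $\mathbf{H}(k)$ that we use are listed as (H1)--(H4) in the Appendix (Section \ref{app}).

\subsection{$\A^1$-homotopy types of smooth surfaces}

Asok and Morel classified smooth proper rational surfaces up to $\A^1$-weak equivalence \cite{am}. They also noted that equivalent $\A^1$-rigid varieties are isomorphic \cite[Lemma 2.1.9]{am}; this does not apply to a variety containing even one affine line. Dubouloz, Madhavan Vijayalakshmi and {\O}stv{\ae}r removed the affineness hypothesis from the theorem of Choudhury and Roy \cite[Theorem 3.12]{dmo}, and the punctured plane is characterised in \cite{cr2}. In the other direction, the Danielewski surfaces give non-isomorphic surfaces equivalent to the same wedge of projective lines (see \cite[Section 5.3]{ao}).

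The work closest to ours is that of Choudhury, Mandal and Roy \cite{cmr}. They show that a smooth affine surface with an $\A^1$-fibration is equivalent to a one-dimensional algebraic space constructed by Dubouloz, and they classify the resulting homotopy types when all fibres are reduced. We allow arbitrary fibres, and we also treat the surfaces with no $\A^1$-fibration.

Suppose that $k$ is algebraically closed of characteristic zero. A smooth affine surface $X$ is of exactly one of the following types.
\begin{itemize}
\item \textbf{Type I:} $\bar\kappa(X)\geq 0$.
\item \textbf{Type II:} $\bar\kappa(X)=-\infty$ and there is no dominant morphism $\A^2\to X$.
\item \textbf{Type III:} there is a dominant morphism $\A^2\to X$.
\end{itemize}
We will see that a surface of type II has a unique $\A^1$-fibration $X\to B_X$. Here $B_X$ is a smooth projective curve and some fibres may be empty. To each finite subgroup $\Gamma$ of $PGL_2(k)$ we attach an explicit space $M_\Gamma$ (Example \ref{models}). For $\Gamma=\Z/d$ it is the cone of the $d$-th power map of $\Gm$. Our main result is the following.

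\begin{theorem}\label{main}
Let $X$ and $Y$ be smooth affine surfaces over an algebraically closed field $k$ of characteristic zero. If $X\simeq Y$, then they are of the same type.
\begin{enumerate}
\item If both are of type I, then $X\simeq Y$ if and only if $X\cong Y$.
\item If both are of type II, then $X\simeq Y$ if and only if there is an isomorphism $B_X\cong B_Y$ under which corresponding fibres have the same list of multiplicities. This holds if and only if some line bundle on $X$ and some line bundle on $Y$ have isomorphic total spaces.
\item If both are of type III, then $X\simeq Y$ if and only if
$$\piet(X)\cong\piet(Y)\quad\text{and}\quad \rk\Pic(X)=\rk\Pic(Y).$$
More precisely, $\Gamma=\piet(X)$ is isomorphic to a finite subgroup of $PGL_2(k)$ and
$$X\simeq M_\Gamma\vee(\PP^1)^{\vee s},$$
where $s=\rk\Pic(X)$ if $\Gamma$ is cyclic and $s=\rk\Pic(X)-1$ otherwise. Every pair $(\Gamma,s)$ with $s\geq0$ occurs.
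\end{enumerate}
\end{theorem}

Part (1) comes from a statement valid in every dimension and over every field: a smooth variety which is not $\A^1$-uniruled can be recovered from its dimension and its sheaf $\pz$ (Theorem \ref{rigidity}). The idea for part (3) is to view an extra component of a fibre as a cone attached along a map from $\Gm$. An explicit homotopy between the attaching maps then lets us run the Euclidean algorithm on the multiplicities in each fibre.

We can now list all the surfaces for which the analogue of \cite[Theorem 1.1]{cr} holds. That theorem is the case $U=\A^1$ of part (1) below.

\begin{theorem}\label{charac}
Let $X$ be a smooth affine surface over a field $k$ of characteristic zero.
\begin{enumerate}
\item Suppose that $\bar\kappa(X)\geq0$, or that $X\cong\A^1\times U$ with $U$ open in $\A^1$. Then every smooth affine surface $Y$ with $Y\simeq X$ is isomorphic to $X$.
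\item Suppose that $k$ is algebraically closed and $X$ is not as in (1). Then there are infinitely many pairwise non-isomorphic smooth affine surfaces $Y$ with $Y\simeq X$.
\end{enumerate}
\end{theorem}

The key step in \cite{cr} is that an $\A^1$-connected complex surface has $\bar\kappa=-\infty$. This condition is not sufficient, even for simply connected affine surfaces (Example \ref{two examples}). We obtain one which is necessary and sufficient.

\begin{corollary}\label{connected}
For a smooth affine surface $X$ over an algebraically closed field of characteristic zero, the following are equivalent.
\begin{enumerate}
\item $X$ is $\A^1$-connected.
\item $\piet(X)$ is trivial and there is a dominant morphism $\A^2\to X$.
\item $X\simeq(\PP^1)^{\vee s}$ for some $s\geq0$.
\end{enumerate}
In this case $s=\rk\Pic(X)$, and $s=0$ if and only if $X\cong\A^2$.
\end{corollary}

\subsection{Organization of the article}
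Section \ref{sec rigid} deals with varieties which are not $\A^1$-uniruled. In Section \ref{sec marked} we replace an $\A^1$-fibred surface by a marked curve, and in Section \ref{sec type} we compute the homotopy types of marked curves. Theorem \ref{main} and Corollary \ref{connected} are proved in Section \ref{sec class}, and Theorem \ref{charac} in Section \ref{sec charac}. In Sections \ref{sec marked}--\ref{sec class} the field $k$ is algebraically closed of characteristic zero.

\section{$\pz$ of a variety which is not $\A^1$-uniruled}\label{sec rigid}

In this section $k$ is any field.

\begin{definition}
A variety $X$ is \textbf{$\A^1$-uniruled} if there are an integral $k$-scheme $T$ of finite type and a dominant morphism $\A^1\times T\to X$ which does not factor through $T$.
\end{definition}

\begin{remark}\label{iitaka}
In characteristic zero a smooth $\A^1$-uniruled variety has $\bar\kappa=-\infty$. Indeed, over $\bar k$ we may replace $T$ by a smooth subvariety for which $\A^1\times T\to X$ is dominant and generically finite. Then $\bar\kappa(X)\leq\bar\kappa(\A^1\times T)=-\infty$ by \cite{ii}.
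\end{remark}

The aim of the section is the following result.

\begin{theorem}\label{rigidity}
Let $X$ and $Y$ be smooth varieties of the same dimension, and suppose that $X$ is not $\A^1$-uniruled. If $\pz(X)\cong\pz(Y)$, then $X\cong Y$.
\end{theorem}

The principle that a homotopy moving a general point forces the existence of affine lines is used in \cite{bhs}, \cite{cr}, \cite{cr2} and \cite{cmr}, in terms of ghost homotopies. We express it through an $\A^1$-invariant quotient of $X$.

Fix an algebraically closed extension $\Omega$ of $k$ of infinite transcendence degree. An $\Omega$-point of an integral scheme is called generic if it lies over the generic point. Let $\Lambda$ be the set of generic points in $X(\Omega)$ together with one more element $*$. Let $\lambda:X(\Omega)\to\Lambda$ fix the generic points and send all others to $*$. The functor sending $U$ to the set of all functions $U(\Omega)\to\Lambda$ is a sheaf, and $\lambda$ defines a morphism from $X$ to it. Let $\sQ$ be the image sheaf. Thus a function $\xi$ belongs to $\sQ(U)$ when there are a Nisnevich covering $p:V\to U$ and a morphism $\phi:V\to X$ with $\xi\circ p=\lambda\circ\phi$.

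\begin{lemma}\label{descent}
Let $k'\subset\Omega$ be finitely generated over $k$, and let $W$ be a smooth connected $k'$-scheme of finite type. Let $p:V\to W$ be a Nisnevich covering and $\phi:V\to X$ a $k$-morphism. Suppose that $\lambda\circ\phi=\xi\circ p$ on $\Omega$-points over $k'$, for a function $\xi$ which is not identically $*$. Then $\phi=f\circ p$ for a dominant morphism $f:W\to X$.
\end{lemma}

\begin{proof}
Since $\xi$ is not identically $*$, some component $V_0$ of $V$ dominates $X$. Let $w\in W(\Omega)$ be generic. It is the image of a generic point of $V_0(\Omega)$, so $\xi(w)\neq *$. Hence $\phi$ takes the same value $\xi(w)$ at all the points over $w$. The two pull-backs of $\phi$ to $V\times_WV$ therefore agree at the generic point of each component. They are equal, because $V\times_WV$ is reduced and $X$ is separated. So $\phi$ descends to $W$.
\end{proof}

\begin{lemma}\label{Q invariant}
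If $X$ is not $\A^1$-uniruled, then $\sQ$ is $\A^1$-invariant.
\end{lemma}

\begin{proof}
Let $\xi\in\sQ(\A^1\times U)$ and $u\in U(\Omega)$, and let $k'\subset\Omega$ be the residue field of $u$. By Lemma \ref{descent}, either $\xi(-,u)$ is identically $*$, or it equals $\lambda\circ f$ for a dominant morphism $f:\A^1_{k'}\to X$. In the second case $f$ factors through $\Spec k'$, since otherwise spreading it out would show that $X$ is $\A^1$-uniruled. So $\xi(-,u)$ is constant in both cases. Hence $\xi$ is the pull-back of its restriction to $\{0\}\times U$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{rigidity}}]
By Lemma \ref{Q invariant} and (H1), we have an epimorphism of sheaves
$$Y\to\pz(Y)\cong\pz(X)\to\sQ.$$
Let $\xi\in\sQ(Y)$ be the corresponding section. The section $\lambda\in\sQ(X)$ lifts locally to $Y$. So there are a Nisnevich covering $p:V\to X$ and a morphism $\sigma:V\to Y$ with $\xi\circ\sigma=\lambda\circ p$. In particular $\xi$ is not identically $*$, and Lemma \ref{descent} gives a dominant morphism $f:Y\to X$ with $\xi=\lambda\circ f$. The morphisms $f\circ\sigma$ and $p$ agree at the generic points of the components of $V$, so they are equal.

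The covering $p$ has a section over a dense open subset of $X$, hence so does $f$. As $\dim X=\dim Y$, the morphism $f$ is birational. Then $\sigma=f^{-1}\circ p$ on a dense open subset of $V$. The two pull-backs of $\sigma$ to $V\times_XV$ thus agree, and $\sigma$ descends to a morphism $X\to Y$ extending $f^{-1}$. Therefore $f$ is an isomorphism.
\end{proof}

\section{First properties of marked curves}\label{sec marked}

Here we attach a sheaf to a curve with multiplicities, and compare it with an $\A^1$-fibred surface. Recall that $k$ is now algebraically closed of characteristic zero.

\begin{definition}
A \textbf{marked curve} consists of a smooth projective curve $B$, a map of sets $\beta:C\to B(k)$ with finite fibres, and a multiplicity function $m:C\to\Z_{>0}$. We require that, outside a non-empty finite set $S\subset B(k)$, each fibre of $\beta$ is one point of multiplicity $1$. For $b\in B(k)$ put
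$$n_b=\#\beta^{-1}(b),\qquad m_b=\min_{\beta(c)=b}m(c),\qquad d_b=\gcd_{\beta(c)=b}m(c),$$
with $m_b=\infty$ and $d_b=0$ if $n_b=0$. The point $b$ is \textbf{special} if $m_b>1$. If $B$ has genus $g$, we put
$$\chi=2-2g-\sum_b\Big(1-\frac1{m_b}\Big).$$
\end{definition}

Let $B^\circ=B\setminus S$. For $b\in S$ choose an affine open neighbourhood $U_b\subset B^\circ\cup\{b\}$ of $b$ and a function $z_b$ on $U_b$ whose divisor is $b$. For $c\in\beta^{-1}(b)$ let $V_c\subset U_b\times\A^1$ be the smooth curve $t^{m(c)}=z_b$. Let $v_c$ be its point over $b$ and put $V_c^\circ=V_c\setminus\{v_c\}$. The \textbf{sheaf of the marked curve} is the pushout
\begin{equation}\label{pushout}
\sC=B^\circ\sqcup_{\coprod_cV_c^\circ}\coprod_cV_c,\qquad c\in\beta^{-1}(S).
\end{equation}
It comes with a morphism $\sC\to B$, which is an isomorphism over $B^\circ$. Deleting a point $c\in\beta^{-1}(S)$ gives a marked curve whose sheaf we denote by $\sC\setminus c$.

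\begin{remark}\label{stalks}
Pushouts commute with stalks. So a germ of $\sC$ at a point $w$ of $W\in Sm/k$ is a morphism $P:\Spec\sO^h_{W,w}\to B$ together with, when $P(w)=b\in S$, a pair
$$(c,y),\qquad c\in\beta^{-1}(b),\quad y\in\sO^h_{W,w},\quad y^{m(c)}=P^*z_b.$$
In particular $\sC(k)=C$.
\end{remark}

\begin{lemma}\label{attach}
Let $W$ be a smooth curve and $P:W\to B$ a non-constant morphism. Let $w\in W(k)$ lie over $b\in S$, with ramification index $e$. Let $c\in\beta^{-1}(b)$, and let $\phi:W\setminus\{w\}\to\sC$ be a lift of $P$.
\begin{enumerate}
\item The map $\phi$ extends to a lift $W\to\sC$ sending $w$ to $c$ if and only if $m(c)$ divides $e$.
\item If $e=m(c)$ and $\phi$ takes values in $\sC\setminus c$, then
$$\sC\cong(\sC\setminus c)\sqcup_{W\setminus\{w\}}W.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The condition in (1) is necessary by Remark \ref{stalks}. If it holds, then $P^*z_b$ has an $m(c)$-th root in $\sO^h_{W,w}$ by Hensel's lemma. So there are an \'etale morphism $V\to W$ with a single point $v$ over $w$, and a $B$-morphism $V\to V_c$ for which $v$ is the only point over $v_c$. The two resulting maps $V\setminus\{v\}\to\sC$ agree, since they lift the same map to $B^\circ$. By (H2),
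$$W=(W\setminus\{w\})\sqcup_{V\setminus\{v\}}V,$$
and (1) follows. If $e=m(c)$, then $V\to V_c$ is \'etale after shrinking $V$, so also $V_c=V_c^\circ\sqcup_{V\setminus\{v\}}V$. Both sides in (2) are then equal to $(\sC\setminus c)\sqcup_{V\setminus\{v\}}V$.
\end{proof}

By part (2), the isomorphism class of $\sC$ does not depend on the $U_b$ and $z_b$. Adding a point to $S$ amounts to a Zariski gluing, so it does not depend on $S$ either.

\begin{example}\label{models}
For $n\in\Z$ let $\psi_n:\Gm\to\Gm$ be the map $a\mapsto a^n$. Take $B=\PP^1$. The fibres not mentioned below are single points of multiplicity $1$.
\begin{enumerate}
\item Take the empty fibre over $\infty$ and one point of multiplicity $d$ over $0$. The sheaf is the pushout $M_d=\Gm\sqcup_{\psi_d,\Gm}\A^1$. We put $M_{\Z/d}=M_d$. Note that $M_1=\A^1$.
\item Let $(m_1,m_2,m_3)$ be a Platonic triple, that is, $(2,2,n)$ with $n\geq2$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Let
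$$\Gamma=\langle\gamma_1,\gamma_2,\gamma_3\mid\gamma_1\gamma_2\gamma_3,\ \gamma_1^{m_1},\ \gamma_2^{m_2},\ \gamma_3^{m_3}\rangle.$$
By Klein's classification, these pairwise non-isomorphic groups are the non-cyclic finite subgroups of $PGL_2(k)$. The quotient map $q:\PP^1\to\PP^1/\Gamma\cong\PP^1$ has three branch points, with ramification indices $m_1,m_2,m_3$. We define $M_\Gamma$ by taking one point of multiplicity $m_i$ over the $i$-th branch point.
\end{enumerate}
The map $\A^1\to M_d$ in (1) is surjective on $k$-points. In (2), $q$ lifts by Lemma \ref{attach} to a map $\PP^1\to M_\Gamma$, which is surjective on $k$-points. So in both cases $\pz(M_\Gamma)(k)$ is a point.
\end{example}

By an $\A^1$-fibration of a smooth affine surface $X$ we mean a morphism $\pi:X\to B$ to a smooth projective curve with generic fibre $\A^1_{k(B)}$. We use three classical results.
\begin{itemize}
\item If $\bar\kappa(X)=-\infty$, then $X$ has an $\A^1$-fibration (\cite{ms}, \cite[Chapter 3]{mi}).
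\item The support of each fibre is a disjoint union of affine lines \cite[Chapter 3, Lemma 1.4.2]{mi}.
\item An affine, faithfully flat morphism of finite type to a smooth curve, with generic fibre $\A^1$ and integral closed fibres, is a Zariski locally trivial $\A^1$-bundle \cite[Theorem 1]{km}.
\end{itemize}
The marked curve of $\pi$ is the set $C$ of irreducible components of the closed fibres, with their multiplicities. The next result is not new. The factorisation is due to Dubouloz, following Danielewski and Fieseler \cite{fi}, and the homotopical conclusion is in \cite[Section 2]{cmr}. We give a proof in our notation.

\begin{proposition}\label{bundle}
Let $\sC$ be the sheaf of the marked curve of $\pi:X\to B$. Then $\pi$ lifts to an $\A^1$-bundle $X\to\sC$. In particular $X\simeq\sC$.
\end{proposition}

\begin{proof}
The open set $X^\circ=\pi^{-1}(B^\circ)$ is an $\A^1$-bundle over $B^\circ$. Let $E_c$ be a component of the fibre over $b\in S$, of multiplicity $m=m(c)$. Remove the other components of this fibre from $\pi^{-1}(U_b)$, and call the result $N$. Let $N'$ be the normalisation of $N\times_{U_b}V_c$.

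Near a point of $E_c$ we have $z_b=uy^m$, where $u$ is a unit and $y$ is an equation of $E_c$. There $N'$ is given by $(t/y)^m=u$. So $N'\to N$ is finite \'etale, and the fibre of $N'$ over $v_c$ is reduced. This fibre consists of $m$ copies of $E_c$, because $E_c\cong\A^1$ is simply connected. Let $X_c\subset N'$ be the complement of all the copies but one. It is affine, since the complement of a divisor in a smooth affine variety is affine. By the third result above, $X_c\to V_c$ is an $\A^1$-bundle. Its restriction to $V_c^\circ$ is $X_c^\circ=X^\circ\times_{B^\circ}V_c^\circ$.

The \'etale morphism $\coprod X_c\to X$ is an isomorphism over $\coprod E_c$. By (H2),
$$X=X^\circ\sqcup_{\coprod_c X_c^\circ}\coprod_cX_c,$$
and this pushout maps to \eqref{pushout}. On stalks we see that $X\times_\sC B^\circ=X^\circ$ and $X\times_\sC V_c=X_c$. As $B^\circ$ and the $V_c$ cover $\sC$, the map $X\to\sC$ is an $\A^1$-bundle. Now apply (H3).
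\end{proof}

\begin{lemma}\label{realise}
Every marked curve comes from an $\A^1$-fibration of a smooth affine surface.
\end{lemma}

\begin{proof}
The complement of the diagonal in $\PP^1\times\PP^1$ is affine and is an $\A^1$-bundle over $\PP^1$. Pull it back along a finite morphism $B\to\PP^1$ and delete the fibres over the points with $n_b=0$. This gives an affine surface $X_0$. For $b\in S$ with $n_b>0$, shrink $U_b$ so that $X_0$ restricts to $U_b\times\Spec k[y]$. Replace this open set by
$$\Big\{z_b^2w+z_b=\prod_{\beta(c)=b}(y-a_c)^{m(c)}\Big\}\subset U_b\times\Spec k[y,w],$$
with distinct $a_c\in k$. Nothing changes over $U_b\setminus\{b\}$. The new surface is smooth along $z_b=0$ by the Jacobian criterion, and it has the required fibres. It is affine over $X_0$, hence affine.
\end{proof}

\section{Existence of $\A^1$ and the homotopy type of a marked curve}\label{sec type}

Let $\sC$ be the sheaf of a marked curve. We show that it is $\A^1$-invariant if $\chi\leq0$, and we put it in a normal form if $\chi>0$ (Theorem \ref{normal form}). The use of the minimal multiplicities $m_b$ is due to Campana \cite{ca}; for their relation with affine lines on surfaces see \cite{zhu}.

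\begin{proposition}\label{nonpositive}
Suppose that $\chi\leq0$. Then every map $\A^1\to\sC$ has constant image in $B$, and $\sC$ is $\A^1$-invariant.
\end{proposition}

\begin{proof}
Suppose that a map $\A^1\to\sC$ induces a morphism $P:\PP^1\to B$ of degree $e>0$. By Lemma \ref{attach}, at most $e/m_b$ points of $\A^1$ lie over a given $b\in S$. Allowing for the point at infinity, the Riemann--Hurwitz formula gives
$$2\leq e(2-2g)-\sum_{b\in S}\big(e-\#P^{-1}(b)\big)\leq e\chi+1.$$
This contradicts $\chi\leq0$ and proves the first statement.

Let $U\in Sm/k$, $W=\A^1\times U$ and $h\in\sC(W)$. Let $h'$ be the pull-back to $W$ of the restriction of $h$ to $\{0\}\times U$. We must show that $h=h'$. By the first statement, applied to each $\A^1\times\{u\}$ with $u\in U(k)$, both sections lift the same morphism $W\to U\to B$. So it suffices to compare their germs at the points of the fibre $W_b$ of this morphism over $b\in S$.

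The set of points of $W_b$ where the germs agree is open and closed. Indeed, every point of $W_b$ lies in the image of a connected \'etale $W$-scheme $V$ on which $h$ and $h'$ are given by morphisms $V\to V_c$ and $V\to V_{c'}$. The scheme $V$ is integral and the maps $\sO^h_{W,w}\to\sO^h_{V,v}$ are injective. So at any point of $W_b$ in the image of $V$, the germs agree if and only if $c=c'$ and these two morphisms are equal.

Since $W_b$ is the product of $\A^1$ with a closed subset of $U$, we are reduced to a point $(0,u)\in W_b$. Let $(c,y_0)$ be the germ of $h|_{\{0\}\times U}$ at $u$. The germs of $h$ and $h'$ at $(0,u)$ are $(c,y)$ and $(c,y')$, where $y'$ is the pull-back of $y_0$, $y$ restricts to $y_0$, and $y^{m(c)}=(y')^{m(c)}$. The henselian local ring is a domain, so $y=\zeta y'$ for a root of unity $\zeta$. Restricting gives $y_0=\zeta y_0$. Thus $\zeta=1$ or $y_0=0$, and in either case $y=y'$.
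\end{proof}

Now suppose that $\chi>0$. Then $B=\PP^1$, and each special point contributes at least $1/2$ to the sum defining $\chi$. So, after a change of coordinate, we are in one of two cases:
\begin{enumerate}
\item[(a)] the special points lie in $\{0,\infty\}$ and $m_0<\infty$;
\item[(b)] there are three special points and their $m_b$ form a Platonic triple.
\end{enumerate}
In particular at most one fibre is empty.

\begin{lemma}\label{line}
Suppose that $\chi>0$ and $n_b>0$. There is a morphism $f:\A^1\to B$ such that $f(0)=b$, $f$ is unramified at $0$, and $f|_{\Gm}$ lifts to $\sC$.
\end{lemma}

\begin{proof}
We find such an $f$ whose ramification index at each $x\neq0$ equals $m_{f(x)}$. Then $f|_{\Gm}$ lifts, by applying Lemma \ref{attach}(1) at one point after another.

In case (a) take $f(x)=x$ if $b=0$, $f(x)=1/x$ if $b=\infty$, and $f(x)=b(1+x)^{m_0}$ otherwise. In case (b) let $q:\PP^1\to B$ be the Galois covering of Example \ref{models}(2). Its ramification index at every point $\tau$ is $m_{q(\tau)}$. The stabiliser of a point over $b$ is cyclic of order $m_b$. Choose the coordinate $\tau$ so that this point is $0$ and its stabiliser acts by roots of unity. Then $q(\tau)=f(\tau^{m_b})$, and $f$ has the required ramification.
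\end{proof}

The next lemma supplies the homotopy on which the classification rests.

\begin{lemma}\label{homotopy}
Let $m\geq1$ and $n\in\Z$. The maps $\psi_n$ and $\psi_{n+m}$, regarded as maps $\Gm\to M_m$, are $\A^1$-homotopic.
\end{lemma}

\begin{proof}
Let $W=\Gm\times\A^1$ with coordinates $(a,s)$, and put
$$x=(1-s)^m+as^m,\qquad Z=\{x=0\}.$$
The set $Z$ meets neither $s=0$ nor $s=1$. Choose $\omega\in k$ with $\omega^m=-1$. The finite \'etale covering $\alpha^m=a$ of $W$ has the section $\alpha=\omega(1-s)/s$ over $Z$. So the preimage of $Z$ is a disjoint union of $m$ copies of $Z$. Deleting all but one of them gives an \'etale morphism $W'\to W$ which is an isomorphism over $Z$. Consider the morphisms
$$a^nx^m:W\setminus Z\to\Gm,\qquad\alpha^nx:W'\to\A^1.$$
On $W'\setminus Z$ the first is the $m$-th power of the second. By (H2) they glue to a map $W\to M_m$. Its restrictions to $s=0$ and $s=1$ are $a^n$ and $a^{n+m}$.
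\end{proof}

\begin{proposition}\label{slide}
Suppose that $\chi>0$. Let $c_0\neq c$ be points over the same $b$, with $m(c_0)=m_b=m$ and $m(c)=n$.
\begin{enumerate}
\item If $n>m$, then replacing the multiplicity of $c$ by $n-m$ does not change the $\A^1$-homotopy type of $\sC$.
\item If $n=m$, then $\sC\simeq(\sC\setminus c)\vee\PP^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Deleting $c$ changes no minimal multiplicity. So Lemma \ref{line} applies to $\sC'=\sC\setminus c$ and gives a morphism $f$ with a lift $r:\Gm\to\sC'$. The morphism $t\mapsto f(t^m)$ has ramification index $m$ at $0$. By Lemma \ref{attach}(1), $r\circ\psi_m$ extends to a map $\A^1\to\sC'$ sending $0$ to $c_0$. Hence $r$ extends to a map $M_m\to\sC'$. By Lemma \ref{homotopy}, the maps $r\circ\psi_n$ and $r\circ\psi_{n-m}$ from $\Gm$ to $\sC'$ are homotopic.

The morphism $t\mapsto f(t^n)$ has ramification index $n$ at $0$. So Lemma \ref{attach}(2) and (H2) give
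$$\sC\cong\Cone(r\circ\psi_n)\simeq\Cone(r\circ\psi_{n-m}).$$
If $n>m$, then Lemma \ref{attach}(2) identifies the last cone with the sheaf of the marked curve in which $c$ has multiplicity $n-m$. If $n=m$, it is the cone of a constant map, which is equivalent to $\sC'\vee\PP^1$.
\end{proof}

For a marked curve with $\chi>0$ we put
$$\Gamma=\Big\langle\gamma_b\ (b\in S)\ \Big|\ \prod_{b\in S}\gamma_b,\ \ \gamma_b^{d_b}\ (b\in S)\Big\rangle,\qquad\rho=1+\sum_{b\in S}(n_b-1).$$

\begin{theorem}\label{normal form}
Suppose that $\chi>0$. Then $\Gamma$ is isomorphic to a finite subgroup of $PGL_2(k)$, and $\sC\simeq M_\Gamma\vee(\PP^1)^{\vee s}$, where $s=\rho$ if $\Gamma$ is cyclic and $s=\rho-1$ otherwise. In particular $\pz(\sC)(k)$ is a point.
\end{theorem}

\begin{proof}
By Example \ref{models} and (H1), all $k$-points of $M_\Gamma\vee(\PP^1)^{\vee s}$ are homotopic and $\pz(-)(k)$ of this wedge is a point. By (H2) we may therefore ignore base points.

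If some fibre has at least two points, apply Proposition \ref{slide}: lower the multiplicity of $c$ if $n>m$, and delete $c$ if $n=m$. Both moves preserve each $d_b$, hence $\Gamma$. They increase no $m_b$, so $\chi$ stays positive. The first move preserves $\rho$ and the homotopy type. The second lowers $\rho$ by one and splits off one $\PP^1$. Each move lowers the sum of the multiplicities over $S$, so the process stops. It remains to prove the theorem when $n_b\leq1$ for all $b$.

\textbf{Case 1:} Some fibre is empty. Then we are in case (a) and $\sC=M_{m_0}$. Here $\Gamma=\Z/m_0$ and $\rho=0$. The moves preserve empty fibres, so the theorem now holds for every marked curve with $\chi>0$ and an empty fibre.

\textbf{Case 2:} No fibre is empty and we are in case (a). Put $m=m_0$ and $n=m_\infty$. Then $\Gamma=\Z/\gcd(m,n)$ and $\rho=1$, and $\sC$ is the cone of $\psi_{-n}:\Gm\to M_m$. Choose $n'>0$ with $n'\equiv-n\pmod m$. By Lemma \ref{homotopy}, $\sC$ is equivalent to the cone of $\psi_{n'}:\Gm\to M_m$. This is the sheaf of the marked curve with empty fibre over $\infty$ and multiplicities $m,n'$ over $0$. It has the same $\Gamma$ and $\rho$, and we conclude by Case 1.

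\textbf{Case 3:} We are in case (b). Then $\Gamma$ is not cyclic, $\sC=M_\Gamma$ and $\rho=1$.
\end{proof}

\section{Classification of affine surfaces}\label{sec class}

We first read off the invariants of the previous section from the surface.

\begin{lemma}\label{dictionary}
Let $\pi:X\to B$ be an $\A^1$-fibration of a smooth affine surface, and let $\sC$ be the sheaf of its marked curve.
\begin{enumerate}
\item If $\chi\leq0$, then $X$ is of type II, $\pi$ is its only $\A^1$-fibration, and $\pz(X)\cong\sC$.
\item If $\chi>0$, then $X$ is of type III, $\piet(X)\cong\Gamma$ and $\rk\Pic(X)=\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\bar\kappa(X)=-\infty$ by Remark \ref{iitaka}, and $X\simeq\sC$ by Proposition \ref{bundle}.

(1) By Proposition \ref{nonpositive}, every morphism $\A^1\to X$ lands in a fibre of $\pi$. So there is no other $\A^1$-fibration and no dominant morphism $\A^2\to X$. The last statement follows from the $\A^1$-invariance of $\sC$ and (H1).

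(2) Lemma \ref{line}, applied to a point of $B^\circ$, gives a map $\A^1\to\sC$ with non-constant image in $B$. The fibre product $\A^1\times_\sC X$ is an $\A^1$-bundle over $\A^1$, so it is isomorphic to $\A^2$. It dominates $X$.

By (H4) and \eqref{pushout}, the finite \'etale coverings of $X$ correspond to those coverings of $B^\circ$ whose pull-back to each $V_c^\circ$ extends to an \'etale covering of $V_c$. This means that the order of the monodromy at $b$ divides $m(c)$ for every $c$ over $b$. So $\piet(X)$ is the profinite completion of $\Gamma$, and $\Gamma$ is finite.

Finally, $\pi^{-1}(B^\circ)\cong\A^1\times B^\circ$ has trivial Picard group, and its units modulo $k^*$ form a free abelian group of rank $\#S-1$. Taking divisors gives an exact sequence
$$\Z^{\#S-1}\to\Z^{\beta^{-1}(S)}\to\Pic(X)\to0.$$
The first map is injective, because at most one fibre is empty. Hence $\Pic(X)$ has rank $\rho$.
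\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
If $X$ is of type I and $Y\simeq X$, then $Y\cong X$ by Remark \ref{iitaka} and Theorem \ref{rigidity}. This proves (1). Every other surface has an $\A^1$-fibration. By Lemma \ref{dictionary} and Theorem \ref{normal form}, the set $\pz(X)(k)$ is infinite in type II and is a point in type III. So equivalent surfaces are of the same type.

For (2), let $\sC_X$ and $\sC_Y$ be the sheaves of the two marked curves. If $X\simeq Y$, then Lemma \ref{dictionary} gives an isomorphism $\theta:\sC_X\to\sC_Y$. The composite $B_X^\circ\to\sC_Y\to B_Y$ extends to a morphism $\bar\theta:B_X\to B_Y$. It is compatible with $\theta$, because $V_c^\circ$ is dense in $V_c$ for each $c$. Doing the same for $\theta^{-1}$ shows that $\bar\theta$ is an isomorphism. On $k$-points, $\theta$ matches the components of corresponding fibres. Enlarge the finite sets $S$ so that they correspond under $\bar\theta$. Lemma \ref{attach}(1), applied to $V_c\to\sC_Y$, shows that $m(\theta(c))$ divides $m(c)$. By symmetry the two are equal. So the marked curves are isomorphic.

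If the marked curves are isomorphic, we may identify $\sC_X$ and $\sC_Y$ with one sheaf $\sC$. We use Danielewski's fibre product argument (see \cite{fi}): $X\times_\sC Y$ is an $\A^1$-bundle over each of the affine varieties $X$ and $Y$. By (H3) it is a line bundle over each of them. Finally, if line bundles on $X$ and $Y$ have isomorphic total spaces, then $X\simeq Y$. This proves (2).

In (3), the two invariants depend only on the homotopy type, by (H4). They determine it, by Lemma \ref{dictionary} and Theorem \ref{normal form}. To realise $(\Gamma,s)$, add $s$ points of multiplicity $1$ to a non-special fibre of the marked curve defining $M_\Gamma$, and apply Lemma \ref{realise}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{connected}}]
Suppose that $X$ is $\A^1$-connected. Then $\pz(X)\cong\pz(\A^2)$, so $X$ is not of type I by Theorem \ref{rigidity}. It is not of type II by Lemma \ref{dictionary}. By (H4), a torsor on $X$ under a finite group $G$ gives a morphism from $\pz(X)=\Spec k$ to the Nisnevich sheaf associated to $H^1_{\mathrm{et}}(-,G)$. So the torsor is generically trivial, and therefore trivial. Thus (1) implies (2).

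Theorem \ref{main}(3) shows that (2) implies (3), since $M_1=\A^1$. A wedge of projective lines is $\A^1$-connected, so (3) implies (1). The Picard group of $(\PP^1)^{\vee s}$ is $\Z^s$, so $s=\rk\Pic(X)=\rho$.

If $\rho=0$, then exactly one fibre is empty and all the others are irreducible. As in Case 1 of Theorem \ref{normal form}, we have $\sC=M_d$ with $d=\#\piet(X)=1$. So $X$ is an $\A^1$-bundle over $\A^1$, and $X\cong\A^2$. The converse is clear.
\end{proof}

\begin{corollary}
Let $X$ and $Y$ be smooth affine complex surfaces dominated by $\A^2$. Then $X\simeq Y$ if and only if $X(\mathbb{C})$ and $Y(\mathbb{C})$ are homotopy equivalent.
\end{corollary}

\begin{proof}
One direction is complex realisation. For the other, $\piet(X)$ is the profinite completion of $\pi_1(X(\mathbb{C}))$, and the Euler characteristic of $X(\mathbb{C})$ is $2-\#S+\sum_{b\in S}n_b=1+\rho$. Now apply Theorem \ref{main}(3).
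\end{proof}

\begin{example}\label{two examples}
For a non-constant polynomial $p(z)$ with simple roots, consider the smooth surface
$$X_p=\{p(z)^2w+p(z)=y^2(y-1)^3\}\subset\A^3.$$
The coordinate $z$ is an $\A^1$-fibration. The fibre over each root of $p$ has two components, of multiplicities $2$ and $3$. So $\piet(X_p)$ is trivial, by the description of coverings in the proof of Lemma \ref{dictionary}. Also $\chi=1-\frac12\deg p$. If $\deg p=1$, then $X_p\simeq\PP^1$, although the fibration has no section over $\A^1$. If $\deg p\geq2$, then $X_p$ is not $\A^1$-connected, and its homotopy type determines the set of roots of $p$ up to an affine change of coordinate.
\end{example}

\section{Characterisation by the $\A^1$-homotopy type}\label{sec charac}

In this section we prove Theorem \ref{charac}. Let $k$ be any field of characteristic zero. The type of a smooth affine surface is by definition its type over $\bar k$. It is a homotopy invariant, by (H4) and Theorem \ref{main}.

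\begin{proposition}\label{any field}
If $X$ is of type II, then $X\to\pz(X)$ is an $\A^1$-bundle. Consequently a smooth affine surface $Y$ is equivalent to $X$ if and only if some line bundles on $X$ and $Y$ have isomorphic total spaces.
\end{proposition}

\begin{proof}
Let $\sC$ be the sheaf of the marked curve of $X_{\bar k}$, and put $\bar R=X_{\bar k}\times_\sC X_{\bar k}$. This is a line bundle over $X_{\bar k}$, so it is an affine variety. As a subsheaf of $X_{\bar k}\times X_{\bar k}$, it consists of the pairs of morphisms which are equal in $\mathbf{H}(\bar k)$. This description is invariant under the Galois group. So $\bar R$ descends to an affine $k$-variety $R$, which is an equivalence relation on the sheaf $X$.

The projection $R\to X$ is an \'etale locally trivial $\A^1$-bundle, hence a torsor under a line bundle. Therefore $X\to X/R$ is an $\A^1$-bundle, where $X/R$ is the quotient sheaf. If $U$ is smooth and affine, a section of $X/R$ over $\A^1\times U$ lifts to a morphism $h:\A^1\times U\to X$. The pair $(h(s,u),h(0,u))$ is a section of $R$, since this is true over $\bar k$. So $X/R$ is $\A^1$-invariant, and it equals $\pz(X)$ by (H1) and (H3). The second statement follows by taking the fibre product of $X$ and $Y$ over $\pz(X)\cong\pz(Y)$.
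\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{charac}(1)}]
If $\bar\kappa(X)\geq0$, use Remark \ref{iitaka} and Theorem \ref{rigidity}. Suppose that $X=\A^1\times U$ with $U\neq\A^1$. Then $X$ and $Y$ are of type II, and $\pz(Y)\cong\pz(X)\cong U$. By Proposition \ref{any field}, $Y$ is an $\A^1$-bundle over $U$. This bundle is trivial, since $U$ is affine and $\Pic(U)=0$. Finally, suppose that $X=\A^2$. Then $Y_{\bar k}\cong\A^2_{\bar k}$ by Corollary \ref{connected}. As in \cite{cr}, we conclude by Kambayashi's theorem that $\A^2$ has no non-trivial separable forms \cite{ka}.
\end{proof}

For part (2) we take $k$ algebraically closed and modify a fibre repeatedly. Surfaces obtained in this way are familiar from the cancellation problem, see \cite{fi} and \cite{fkz}. As in those works, we tell them apart at infinity.

For a reduced curve $T=\sum T_i$ on a smooth projective surface, put $\Delta(T)=\det(-T_i\cdot T_j)$, with $\Delta(\emptyset)=1$. Let $D$ be the boundary of a smooth projective completion of $X$ with simple normal crossings. Let $\delta(X)$ be the order of the torsion subgroup of the cokernel of the intersection matrix of $D$. The \textbf{branches} at a component $G$ of $D$ are the connected components of $D-G$. We call $G$ \textbf{essential} if at least three of its branches have $|\Delta|\neq1$. Let $N(X)$ be the set of numbers $|\Delta(T)|\neq1$, where $T$ runs over the branches at essential components. This is a finite set.

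\begin{lemma}\label{infinity}
The number $\delta(X)$ and the set $N(X)$ do not depend on the completion.
\end{lemma}

\begin{proof}
Any two completions are dominated by a third, so it suffices to blow up one point of $D$. This adds an orthogonal summand $\langle-1\rangle$ to the intersection lattice of $D$, and $\delta$ does not change. Let $G$ be an old component. If the point lies on a branch at $G$, the lattice of that branch acquires a summand $\langle-1\rangle$. Otherwise a new branch with $\Delta=1$ appears. The remaining branches at $G$ are unchanged. The exceptional curve has at most two branches, so it is not essential.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{charac}(2)}]
Choose an $\A^1$-fibration $\pi:X\to B$ and extend it to a $\PP^1$-fibration $\bar X\to B$ of a smooth projective completion. The boundary $D$ consists of a section $H$ and of curves $T_b$ contained in the fibres, and it has simple normal crossings. By contracting curves, we may assume that $T_b$ is a smooth fibre when $b\notin\pi(X)$. When $b\in\pi(X)$, the curve $T_b$ is a proper part of a fibre, so it is negative definite and $\Delta(T_b)>0$.

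Let $F$ be a smooth fibre, and let $T=\sum T_i$ be a curve contained in other fibres. Replacing $T_i$ by $T_i-(T_i\cdot H)F$ splits the lattice of $H+F+T$ into the unimodular lattice of $H+F$ and a copy of the lattice of $T$. Hence
\begin{equation}\label{split}
\Delta(H+F+T)=-\Delta(T),
\end{equation}
and
\begin{equation}\label{delta}
\delta(X)=\prod_{b\in\pi(X)}\Delta(T_b)\qquad\text{if }\pi(X)\neq B.
\end{equation}

Let $E$ be a component of a fibre of $\pi$, with closure $\bar E$. Blow up a point of $E$ and remove the strict transform of $E$. The resulting surface $X_1$ is affine over $X$, hence affine. In it, $E$ has been replaced by a component of the same multiplicity. Repeating this with the new component gives smooth affine surfaces $X_1,X_2,\dots$ with the same marked curve as $X$. So $X_j\simeq X$ by Proposition \ref{bundle}.

The boundary of $X_j$ is $D+L_j$, where $L_j$ is a chain of $j$ curves of self-intersections $\bar E^2-1,-2,\dots,-2$. Only the first of these meets $D$. Let $T\subset D$ and put $\Delta_j=\Delta(T+L_j)$, with $\Delta_0=\Delta(T)$. Expanding the determinant gives $\Delta_1=\Delta_0+\Delta(T+\bar E)$ and $\Delta_{j+1}=2\Delta_j-\Delta_{j-1}$. Therefore
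\begin{equation}\label{growth}
\Delta(T+L_j)=\Delta(T)+j\,\Delta(T+\bar E).
\end{equation}
In the first three cases below we choose $E$ so that the $X_j$ fall into infinitely many isomorphism classes.

\textbf{Case 1:} $\pi(X)=B$. Take for $E$ a general fibre. By \eqref{split}, $\Delta(D+\bar E)=-\prod_b\Delta(T_b)\neq0$. By \eqref{growth} with $T=D$, the numbers $\delta(X_j)$ tend to infinity.

\textbf{Case 2:} $\pi(X)\neq B$ and some fibre $\pi^{-1}(b)$ has at least two components. Take for $E$ one of them. Then $T_b+\bar E$ is a proper part of a fibre, so $\Delta(T_b+\bar E)>0$. By \eqref{delta} and \eqref{growth}, the numbers $\delta(X_j)$ tend to infinity.

\textbf{Case 3:} $\pi(X)\neq B$ and some fibre is $\pi^{-1}(b)=mE$ with $m\geq2$. Contract the fibre of $\bar X$ over $b$ to a smooth one, and then blow up the successive centres of $\bar E$ until $\bar E$ reappears. The resulting surface is obtained from $\bar X$ by contracting boundary curves, so we may take it as $\bar X$. Each centre after the first lies on the previous exceptional curve, and $\bar E$ is the last exceptional curve.

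Since $m\geq2$, some centre is a point where two components of the fibre meet. Let $G$ be the exceptional curve of the last such centre. We have $G\neq\bar E$, because $E\cong\A^1$ meets the boundary in one point only. Say that $l\geq1$ blow-ups follow $G$. In the boundary of $X_j$, one branch at $G$ is a chain of $l+j-1$ curves of self-intersection $-2$, so it has $\Delta=l+j$.

The fibre minus $G$ has two other connected components $T'$ and $T''$. They contain the two curves through the centre which produced $G$. Let $\mu'$ and $\mu''$ be the multiplicities of these curves in the fibre, so that $G$ has multiplicity $\mu=\mu'+\mu''$. The full fibre has intersection number zero with each of its components. So the intersection matrix of $T'$ kills the vector of multiplicities of $T'$ modulo $\mu$. As $\mu$ does not divide $\mu'$, we get $|\Delta(T')|\neq1$. Similarly $|\Delta(T'')|\neq1$.

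The section $H$ meets a component of multiplicity $1$, which lies in $T'$, say. Then $T''$ is a branch at $G$. The branch containing $T'$ also contains $H$ and a smooth fibre, so its determinant is divisible by $\Delta(T')$ by \eqref{split}. Hence $G$ is essential and $l+j\in N(X_j)$ for all $j\geq1$. By Lemma \ref{infinity}, each isomorphism class contains only finitely many of the $X_j$.

\textbf{Case 4:} $U=\pi(X)\neq B$ and all non-empty fibres are integral. Then $X$ is a line bundle over the affine curve $U$. If $U$ were rational, $X$ would be as in (1). So $B$ has positive genus. The group $\Pic(U)$ is a quotient of $\Pic^0(B)$ by a finitely generated subgroup, so it has elements of arbitrarily large finite order. The total space of any line bundle $L$ on $U$ is equivalent to $X$. Its Picard group is $\Pic(U)$ and its canonical class is $\omega_U\otimes L^{-1}$. The order of this class takes infinitely many values as $L$ varies, which completes the proof.
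\end{proof}

\begin{remark}
Theorem \ref{main}(3) does not extend to arbitrary fields with the invariants taken over $\bar k$. The real quadrics $x^2+y^2+z^2=1$ and $x^2+y^2-z^2=1$ are isomorphic over $\mathbb{C}$. They are not equivalent in $\mathbf{H}(\mathbb{R})$, since their real points form a sphere and a cylinder. We do not classify surfaces of type III over such fields. In positive characteristic, we prove only Theorem \ref{rigidity}.
\end{remark}

\begin{question}
Let $X$ and $Y$ be $\A^1$-weakly equivalent surfaces of type III over an algebraically closed field of characteristic zero. Are there vector bundles on $X$ and $Y$ with isomorphic total spaces, as there are in types I and II?
\end{question}

\section{Appendix}\label{app}

We collect the standard properties of $\mathbf{H}(k)$ used above. The reference is \cite{mv}; see also \cite[Section 2]{am}. A sheaf $\sF$ is $\A^1$-invariant if $\sF(U)\to\sF(\A^1\times U)$ is bijective for all $U\in Sm/k$. The sheaf $\pz(\sF)$ is associated to the presheaf $U\mapsto\mathrm{Hom}_{\mathbf{H}(k)}(U,\sF)$, and $\sF$ is $\A^1$-connected if $\pz(\sF)=\Spec k$.

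\begin{itemize}
\item[(H1)] For every sheaf $\sF$, the map $\sF\to\pz(\sF)$ is an epimorphism. If $\sF$ is $\A^1$-invariant, then it is $\A^1$-local and this map is an isomorphism. In that case morphisms from a sheaf to $\sF$ in $\mathbf{H}(k)$ are the same as morphisms of sheaves.

\item[(H2)] If an \'etale morphism $V\to W$ in $Sm/k$ is an isomorphism over a reduced closed subscheme $Z$, then $W=(W\setminus Z)\sqcup_{V\setminus Z}V$ as sheaves. A pushout of sheaves along a monomorphism is a homotopy pushout. In particular, for $\phi:\Gm\to\sF$, the homotopy type of
$$\Cone(\phi)=\sF\sqcup_{\phi,\Gm}\A^1$$
depends only on the class of $\phi$ in $\mathbf{H}(k)$. If $\phi$ is constant, the cone is $\sF\vee(\A^1/\Gm)\simeq\sF\vee\PP^1$. Likewise, the homotopy type of a wedge depends only on the homotopy types of the summands and the classes of their base points in $\pz(-)(k)$.

\item[(H3)] A morphism of sheaves $\mathcal{E}\to\sF$ is an $\A^1$-bundle if its pull-back along every $W\to\sF$ with $W\in Sm/k$ is Nisnevich locally isomorphic to $\A^1\times W$ over $W$. As $W$ is reduced, the pull-back is then a torsor under a line bundle, and it is a line bundle if $W$ is affine. An $\A^1$-bundle is an $\A^1$-weak equivalence. For a smooth scheme $\sF$ this is \cite[Section 3, Example 2.3]{mv}. The general case follows by writing $\sF$ as a homotopy colimit of smooth schemes, because homotopy colimits of simplicial Nisnevich sheaves are stable under base change.

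\item[(H4)] Extension of the base field, and complex and real realisation, preserve weak equivalences. The Picard group of smooth schemes is representable in $\mathbf{H}(k)$. In characteristic zero, the \'etale classifying space of a finite group is $\A^1$-local \cite[Section 4]{mv}. So $\A^1$-weakly equivalent smooth varieties have isomorphic Picard groups and, in characteristic zero, isomorphic \'etale fundamental groups.
\end{itemize}

\end{document}
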